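\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tP}{\tilde P}
\newcommand{\ulin}{u_{\mathrm{lin}}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Large-data scattering for generic NLS]{Large-data scattering for generic NLS with non-vanishing boundary conditions}
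\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove scattering at arbitrary energy for radial solutions to
$$(i\partial_t+\Delta)\psi=f(|\psi|^2)\psi$$
in three dimensions with $\psi\to1$ as $|x|\to\infty$. The nonlinearity is a Baire-generic smooth perturbation of the cubic-quintic or the Gross--Pitaevskii nonlinearity. For such $f$, all radial solutions of finite energy scatter if and only if the constant state is a global minimizer of the energy.

The Morawetz identity for this problem contains a term with no sign. We show that for generic $f$ a solution must radiate whenever a local extremum of its density changes in time. For solutions that do not radiate, this turns the bad term into the derivative of a bounded function.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of large solutions to
\begin{equation}\label{nls}
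(i\partial_t+\Delta)\psi=f(|\psi|^2)\psi,\quad (t,x)\in\R\times\R^3,\qquad \lim_{|x|\to\infty}\psi(t,x)=1.
\end{equation}
We fix $\gamma>0$ and $\kappa\in\{0,1\}$ and consider nonlinearities
\begin{equation}\label{f}
f(\rho)=\gamma(\rho-1)+\kappa(\rho-1)^2+g(\rho).
\end{equation}
Here $g$ ranges over the Fr\'echet space $\Sw$ of real Schwartz functions on $[0,\infty)$ with $g(1)=g'(1)=0$. When $g=0$, equation \eqref{nls} is the Gross--Pitaevskii equation if $\kappa=0$. It is the cubic-quintic NLS studied by Killip, Murphy, and Visan \cite{KMV} if $\kappa=1$ and $\gamma\in(0,1)$. On a bounded range of densities, every smooth $f$ with $f(1)=0<f'(1)$ has the form \eqref{f}.

We write $\psi=1+u=1+u_1+iu_2$, $\rho=|\psi|^2$, and $q=q(u)=\rho-1$. The flow conserves
$$
E(u)=\int_{\R^3}\tfrac12|\nabla u|^2+W(\rho)\,dx,\qquad W(\rho):=\tfrac12\int_1^\rho f(s)\,ds.
$$
As in \cite{KMV}, the energy space is $\E=\{u\in\dot H^1(\R^3):q(u)\in L^2\}$, and we set $\|u\|_\E=\|\nabla u\|_{2}+\|q(u)\|_{2}$. The linearization about $u=0$ is diagonalized by $Vu=u_1+iUu_2$, where
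$$
\langle\nabla\rangle=\sqrt{2\gamma-\Delta},\qquad U=|\nabla|\langle\nabla\rangle^{-1},\qquad H=|\nabla|\langle\nabla\rangle .
$$
Its solutions are $\ulin(t)=V^{-1}e^{-itH}Vu_+$ with $Vu_+\in H^1$. We say that $u$ \emph{scatters} as $t\to\infty$ if, for some such $u_+$,
\begin{equation}\label{scat}
\|u(t)-\ulin(t)\|_{\dot H^1}+\|q(u(t))-2\Re\ulin(t)\|_{L^2}\to0,
\end{equation}
and similarly as $t\to-\infty$. By the computations in \cite[\S6]{KMV}, this is the mode of convergence in \cite[Theorem~1.1]{KMV}.

That theorem constructs a solution scattering to any prescribed $u_+$ when $\kappa=1$, $g=0$, and $\gamma\in[\frac23,1)$. This is the part of the range $0<\gamma<1$ in which $W\geq0$. Our main result addresses the converse problem, asymptotic completeness.

\begin{theorem}\label{T:main}
There is a dense $G_\delta$ set $\G\subset\Sw$ such that for every $g\in\G$ the following are equivalent.
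\begin{itemize}
\item[(i)] $W(\rho)\geq0$ for all $\rho\geq0$.
\item[(ii)] For every radial $u_0\in\E$, the solution to \eqref{nls} with data $1+u_0$ is global and scatters in both time directions.
\end{itemize}
\end{theorem}

Let $\mathcal U\subset\Sw$ be the open set on which $W>0$ away from $\rho=1$. It contains $g=0$ when $\gamma>\frac23\kappa$. At bounded energy, the conclusion is stable under perturbation of $f$.

\begin{corollary}\label{C:open}
For each $E_0>0$ there is an open dense subset of $\mathcal U$ on which every radial solution with $E(u)\leq E_0$ scatters.
\end{corollary}

\begin{remark}
The data are subject to no smallness, decay, or non-vanishing assumption, and the perturbation $g$ preserves all the Euclidean, Galilean, and gauge symmetries. Some symmetry of the data is necessary because of traveling waves \cite{Maris}. The theorem produces good nonlinearities arbitrarily close to the cubic-quintic one, but we do not decide whether (ii) holds for $g=0$ itself.
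\end{remark}

Let us recall what is known about scattering for \eqref{nls}. Gustafson, Nakanishi, and Tsai \cite{GNT1,GNT3} treated small solutions of the Gross--Pitaevskii equation, using weighted spaces in three dimensions. Killip, Murphy, and Visan \cite{KMV2} proved scattering for small weighted data in the cubic-quintic case. Guo, Hani, and Nakanishi \cite{GHN} proved scattering for the Gross--Pitaevskii equation with small radial data in the energy space, and more generally with angular regularity. We know of no published scattering theorem for general large radial data.

For solutions that vanish at infinity, Tao \cite{Tao1,Tao2} showed that large solutions split into a free wave and a remainder with compactness properties; see also Liu and Soffer \cite{LS}. Our first step is a result of this type for \eqref{nls}, valid for \emph{every} $g$. Call a global solution that is bounded in $\E$ \emph{non-radiating} if $e^{itH}Vu(t)$ tends weakly to zero as $t\to\pm\infty$ (Definition~\ref{D:nr}).

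\begin{theorem}\label{T:attr}
Let $g\in\Sw$ and let $u$ be a radial solution on $[0,\infty)$ that is bounded in $\E$. Then there is a linear solution $\ulin$ such that every sequence $t_n\to\infty$ has a subsequence along which
$$
\|u(t_n)-\ulin(t_n)-u^\infty(0)\|_{\dot H^1}+\|q(u(t_n))-2\Re\ulin(t_n)-q(u^\infty(0))\|_{L^2}\to0
$$
for some smooth radial non-radiating solution $u^\infty$.
\end{theorem}

The radiation term is extracted as a weak limit, as in \cite{Nak,GNT3,KMV}, and we separate incoming from outgoing waves as in \cite{Tao1,KTV}. The nonlinearity is quadratic and $u_2$ decays slowly. In place of a normal form, we handle this with the wave equation for the density, whose source is the double divergence of an integrable tensor. That equation goes back to Lighthill \cite{Lig}; compare also \cite{BDS}.

The main difficulty is to show that non-radiating solutions vanish. For radial solutions, the Morawetz identity reads
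\begin{equation}\label{Mor}
\frac{d}{dt}\int_0^\infty\Im(\bar\psi\psi_r)\,dr=-\Im(\bar\psi\psi_t)(t,0)-2W(\rho(t,0))-4\int_0^\infty\frac{|\psi_r|^2}{r}\,dr .
\end{equation}
The first term on the right has no sign. If $\rho(t,0)$ is constant, it is a multiple of the derivative of the phase at the origin. That phase can wind only through \emph{phase slips}, at which $\psi$ vanishes momentarily. Both obstacles are therefore changes in a local extremum of $\rho(t,\cdot)$.

To exclude them, we add to $f$ a small narrow bump at a density $c$. This creates a source concentrated on the curve $\{\rho=c\}$ in the $(t,r)$ plane. When a local extremum crosses the level $c$, the curve moves with infinite speed, and it emits waves of frequency $\Lambda$ with amplitude at least $\Lambda^{-2}$ times the mass of the bump. A non-radiating solution is too smooth far from the origin to accommodate such waves. A category argument then yields $\G$.

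Komech conjectured that all solutions of generic Hamiltonian equations relax to stationary orbits; see the survey \cite{KKo}, and \cite{KK} for a proof in a model with a point nonlinearity. Sigal \cite{Sig} showed that periodic solutions are generically destroyed by radiation. The principle that a singular source must radiate appears in linear scattering theory \cite{BPS,CV}. We borrow these points of view, though none of the results.

Section~\ref{S:not} contains the linear estimates. Section~\ref{S:rad} treats well-posedness and the radiation term, and Section~\ref{S:hi} treats high frequencies. We prove Theorem~\ref{T:attr} in Section~\ref{S:attr}, construct $\G$ in Section~\ref{S:gen}, and prove Theorem~\ref{T:main} and Corollary~\ref{C:open} in Section~\ref{S:proof}.

\section{Notation and useful lemmas}\label{S:not}

\subsection{Some notation}
All solutions are radial. We regard a radial function $y$ as an even function of $r\in\R$ and put $y^\sharp(r)=ry(r)$. We use the real inner product $\langle y,z\rangle=\Re\int y\bar z$, and $\langle\la\rangle=\sqrt{2\gamma+\la^2}$. The letter $M$ denotes an arbitrarily large exponent, on which implicit constants may depend. Unless stated otherwise, they may also depend on $\gamma$, on a bound $K$ for the size of the solution (Definition~\ref{D:b}), and on finitely many seminorms of $g$.

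\subsection{Basic harmonic analysis}
For dyadic $\la$, the projection $P_{\leq\la}$ has a smooth radial symbol equal to $1$ for $|\xi|\leq\la$ and to $0$ for $|\xi|\geq2\la$. Let $P_\la=P_{\leq\la}-P_{\leq\la/2}$ and $\tP_\la=P_{\la/2}+P_\la+P_{2\la}$.

When restricted to frequency $\la$, each multiplier below has a kernel that decays rapidly at scale $\la^{-1}$. It is thus bounded on every $L^p$. For $\la,R\geq1$, it also has norm $O(\la^{-M})$ from $L^p(|x|<R)$ to $L^p(|x|>2R)$. We call this property \emph{pseudolocality}. We will often use Bernstein's inequalities and the radial Sobolev inequality
\begin{equation}\label{Strauss}
|u(x)|\lesssim|x|^{-1/2}\|\nabla u\|_2 .
\end{equation}

\subsection{Linear estimates}
By \cite{GNT1} (see also \cite[\S2]{KMV}), uniformly in $\la$,
\begin{equation}\label{disp}
\|e^{-itH}P_\la y\|_p\lesssim|t|^{-(\frac32-\frac3p)}\|y\|_{p'},\qquad 2\leq p\leq\infty .
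\end{equation}

\begin{lemma}[Outgoing and incoming waves]\label{L:io}
For dyadic $\la$ and $R\geq0$ there are operators $Q^\pm$ on radial $L^2$ functions, with range at frequencies $\frac\la2\leq|\xi|\leq2\la$, such that $Q^++Q^-=P_\la1_{|x|>R}$ and the following holds. Let $\|y\|_2\leq1$, and put
$$\varphi(s)=e^{-isH}Q^\pm y,\qquad L(s)=\la^{-1}+R+\langle\la\rangle|s| .$$
Then there is $c_0=c_0(\gamma)>0$ such that for $\pm s\geq0$ and $T\geq0$,
\begin{gather}
|\varphi(s,x)|\lesssim\la^{3/2}(\la L(s))^{-M}\quad\text{if }|x|\leq c_0L(s),\label{io1}\\
\|\varphi(s)\|_2\lesssim1,\qquad\|\varphi(s)\|_\infty\lesssim\la^{1/2}L(s)^{-1},\label{io2}\\
\int_{\pm s\geq T}\|\varphi(s)\|_\infty\,ds\lesssim\langle\la\rangle^{-1/2}(\la L(T))^{-1/4}.\label{io3}
\end{gather}
\end{lemma}

\begin{proof}
The map $y\mapsto y^\sharp$ is a multiple of an isometry onto the odd functions in $L^2(\R)$, and it turns radial multipliers into even ones. Let $P_\la^\pm$ be the part of the one-dimensional $P_\la$ supported in $\pm\xi>0$. Define
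$$
(Q^\pm y)^\sharp=P_\la^\pm1_{r>R}\,y^\sharp+P_\la^\mp1_{r<-R}\,y^\sharp ,
$$
which is odd. We treat $Q^+$ and $s\geq0$; the other case is symmetric.

For $\xi\sim\la$ we have $H'\geq2c_1\langle\la\rangle$ for some $c_1>0$, as well as $H''\sim\la/\langle\la\rangle$ and $|H^{(j)}|\lesssim\langle\la\rangle\la^{1-j}$. By non-stationary phase, the kernel $k_s$ of $e^{-isH}P_\la^+$ obeys
$$
|k_s'(a)|\lesssim\la^2(1+\la|a|+\la\langle\la\rangle s)^{-M}\quad\text{for }a\leq c_1\langle\la\rangle s .
$$
Cauchy--Schwarz and reflection give
$$|\partial_r\varphi^\sharp(s,r)|\lesssim\la^{3/2}(\la L)^{-M}\quad\text{for }|r|\leq\tfrac R2+c_1\langle\la\rangle s.$$
Since $\varphi^\sharp(s,0)=0$, this proves \eqref{io1} when $\la L\geq2$. When $\la L\leq 2$, \eqref{io1} is Bernstein's inequality.

In the region $|x|>c_0L$ we have $|\varphi|\lesssim L^{-1}\|\varphi^\sharp\|_\infty\lesssim\la^{1/2}L^{-1}$, which gives \eqref{io2}. By van der Corput's lemma, $\|k_s\|_\infty\lesssim(|s|\la/\langle\la\rangle)^{-1/2}$. The $TT^*$ argument then yields $\|\varphi^\sharp\|_{L^4_sL^\infty_r}\lesssim(\langle\la\rangle/\la)^{1/4}$. Since $\|L^{-1}\|_{L^{4/3}(s\geq T)}\sim\langle\la\rangle^{-3/4}L(T)^{-1/4}$, H\"older's inequality and \eqref{io1} give \eqref{io3}.
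\end{proof}

\section{Well-posedness and the radiation term}\label{S:rad}

In terms of $u$, equation \eqref{nls} reads
\begin{equation}\label{equ}
(i\partial_t+\Delta)u-2\gamma u_1=N(u).
\end{equation}
Here $N$ is the sum of a polynomial in $(u_1,u_2)$, with terms of degrees two to five, and of $\Phi(u):=g(|1+u|^2)(1+u)$. All derivatives of $\Phi$ are bounded, and $\Phi(0)=\Phi'(0)=0$.

\begin{definition}\label{D:b}
A \emph{bounded solution} on $I=\R$ or $I=[0,\infty)$ is a radial distributional solution to \eqref{equ}, weakly continuous in $\dot H^1$, whose \emph{size}
$$\sup_{t\in I}\bigl(\|u(t)\|_\E+\|u\|_{L^{10}([t,t+1]\times\R^3)}\bigr)$$
is finite.
\end{definition}

\begin{proposition}\label{P:wp}
For radial $u_0\in\E$ there is a unique maximal solution $u\in C(I;\E)$ with $\nabla u$ locally in the Strichartz spaces, and it conserves $E$. If $\|u(t)\|_\E\leq K$ for $t\in I\cap[0,\infty)$, then $u$ is a bounded solution on $[0,\infty)$, of size controlled by $K$ and $g$. If $W\geq0$, this is so for all $u_0$, with $K$ controlled by $E(u_0)$ and $g$. The bounds are locally uniform in $g$.
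\end{proposition}

\begin{proof}
For $g=0$ see \cite{Ger}, \cite{KOPV}, and \cite[\S3]{KMV}. The argument does not depend on the exact form of the subcritical terms. Indeed, we have $(i\partial_t+\Delta)u=\kappa|u|^4u+\mathcal R(u)$, with $\mathcal R(0)=0$, $|\mathcal R'|\lesssim1+|u|^3$, and $|\mathcal R''|\lesssim1+|u|^2$. On an interval $J$ with $|J|\leq1$, the dual Strichartz norm of $\nabla\mathcal R(u)$ is therefore $O(|J|^{1/4}(1+\|u\|_{\dot S^1(J)})^4)$, where $\dot S^1$ is the Strichartz norm of $\nabla u$. This gives the local theory.

Combining it with the global bounds and stability theory for the defocusing quintic NLS \cite{CKSTT}, as in \cite{TVZ}, we obtain $\|u\|_{\dot S^1(J)}\leq C(K)$ whenever $|J|\leq c(K)$. The function $u-P_{\leq1}u_0$ solves an equation of the same type in $H^1$. Hence $u\in C(I;\E)$, and conservation of energy follows by the usual regularization.

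If $W\geq0$, the energy controls $\|\nabla u\|_2$. We have $q^2\lesssim W$ for $\rho$ near $1$ and for $\rho$ large, and $q^2\lesssim|u|^6$ elsewhere. Thus the energy controls $\|q\|_2$ too.
\end{proof}

\begin{lemma}\label{L:weak}
Let $g_n\to g$, and let $u_n$ be corresponding solutions of size at most $K$ on intervals exhausting $\R$. Along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $\dot H^1$ for all $t$, where $u$ is a bounded solution of size at most $K$.
\end{lemma}

\begin{proof}
The time derivatives are bounded in $H^{-1}_{\rm loc}$. By the theorems of Arzel\`a--Ascoli and Rellich, a subsequence converges in $C_{\rm loc}(\R;L^5_{\rm loc})$. This suffices to pass to the limit in \eqref{equ}. The size is lower semicontinuous.
\end{proof}

We use two diagonal forms of the equation. The first, for $v=Vu$, is
\begin{equation}\label{eqv}
(i\partial_t-H)v=F:=U\Re N(u)+i\Im N(u).
\end{equation}
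For the second, put $p=\Im(\bar\psi\nabla\psi)$ and
$$
\Pi:=\rho f-2W-\gamma q=(\tfrac\gamma2+\kappa)q^2+\tfrac{2\kappa}3q^3+\Pi_g,\qquad\Pi_g:=\rho g-\int_1^\rho g .
$$
The local conservation laws of mass and momentum are
$$
q_t=-2\dv p,\qquad\partial_tp_j=\partial_j(\tfrac12\Delta q-\gamma q)-\partial_k\Sigma_{jk},
$$
where $\Sigma_{jk}:=2\Re(\partial_j\bar u\,\partial_ku)+\delta_{jk}\Pi$. They hold for bounded solutions by mollification in $x$, because $f(\rho)\psi\in L^2_{\rm loc}(I\times\R^3)$. Consequently $Z:=\frac12q-iH^{-1}\dv p$ solves
\begin{equation}\label{eqZ}
(i\partial_t-H)Z=S:=-H^{-1}\partial_j\partial_k\Sigma_{jk}.
\end{equation}
The two variables differ by
\begin{equation}\label{D}
D:=Z-v=\tfrac12|u|^2-iH^{-1}\dv\Im(\bar u\nabla u).
\end{equation}
As $q\in L^2\cap L^3$, we have $\Sigma\in L^\infty_tL^1_x$. Also $\bar u\nabla u\in L^\infty_tL^{3/2}_x$. Therefore, for all $\la$,
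\begin{equation}\label{SD}
\|\tP_\la S\|_{L^\infty_tL^1_x}\lesssim\la/\langle\la\rangle,\qquad\|\tP_\la D\|_{L^\infty_tL^{3/2}_x}\lesssim\la^{-1}.
\end{equation}

Suppose that $t_*$ lies at distance $d>0$ from $[t_1,t_2]$. Duhamel's formula for \eqref{eqZ}, together with \eqref{disp} and \eqref{SD}, gives
\begin{equation}\label{Cauchy}
\bigl\|P_\la\bigl[e^{-i(t_*-t_2)H}v(t_2)-e^{-i(t_*-t_1)H}v(t_1)\bigr]\bigr\|_\infty\lesssim d^{-1/2},
\end{equation}
uniformly in $\la$. For the terms containing $D$ we used
$$\|P_\la e^{-i\tau H}D\|_\infty\lesssim\la\|P_\la e^{-i\tau H}D\|_3\lesssim|\tau|^{-1/2}.$$
Taking $t_*=0$, we see that $P_\la e^{itH}v(t)$ and $P_\la e^{itH}Z(t)$ have a common weak limit $P_\la z_+$ in $L^2$ as $t\to\infty$. Since $\nabla v$ and $P_{\leq1}Z$ are bounded in $L^2$, we have $z_+\in H^1$. We set $\ulin(t)=V^{-1}e^{-itH}z_+$.

\begin{definition}\label{D:nr}
A bounded solution on $\R$ is \emph{non-radiating} if $P_\la e^{itH}v(t)\rightharpoonup0$ as $t\to\pm\infty$, for every $\la$.
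\end{definition}

By \eqref{Cauchy}, this is equivalent to
\begin{equation}\label{nr}
\|P_\la e^{-i\tau H}v(t)\|_\infty\lesssim|\tau|^{-1/2}\quad\text{for all }t\in\R,\ \tau\neq0,\text{ and }\la .
\end{equation}

\begin{lemma}\label{L:limnr}
The limit in Lemma~\ref{L:weak} is non-radiating in each of the following cases:
\begin{itemize}
\item[(a)] $u_n=u(t_n+\cdot)$ for one bounded solution $u$ on $[0,\infty)$, and $t_n\to\infty$;
\item[(b)] every $u_n$ is non-radiating.
\end{itemize}
\end{lemma}

\begin{proof}
The bound \eqref{nr} survives weak limits, which proves (b). In case (a), \eqref{Cauchy} gives \eqref{nr} for $u_n$ up to the error $\|P_\la e^{-i(t_n+t+\tau)H}y\|_\infty$. Here $y=v(0)$ if $\tau>0$, and $y=z_+$ if $\tau<0$. The error tends to zero by \eqref{disp} and density.
\end{proof}

\section{Estimates at high frequency}\label{S:hi}

For $\la\geq1$ we set $\eps_\la:=\la\|P_\la v\|_{L^\infty_tL^2_x}\sim\|\nabla P_\la u\|_{L^\infty_tL^2_x}\lesssim1$. The basic estimate uses \eqref{eqv} for short times, where \eqref{eqZ} would lose derivatives, and \eqref{eqZ} for long times.

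\begin{lemma}\label{L:step}
Let $\la\geq1$, decompose $\tP_\la F=F'+F''$, and put
$$
\N_\la(R):=\sup_t\Bigl\{\la\|F'\|_{L^{3/2}(|x|>R)}+\la\|\tP_\la D\|_{L^{3/2}(|x|>R)}+\|\tP_\la S\|_{L^1(|x|>R)}\Bigr\}.
$$
If $u$ is non-radiating, then
\begin{equation}\label{step1}
\eps_\la\lesssim\la^{-1/32}\N_\la(0)+\la^{1/2}\|F''\|_{L^\infty_tL^1_x}.
\end{equation}
If moreover $F''=0$ and $R\geq1$, then
\begin{equation}\label{step2}
\la\|P_\la v\|_{L^\infty_tL^2(|x|>R)}\lesssim\la^{-1/32}\N_\la(c_0R)+\la^{-M}\N_\la(0).
\end{equation}
For a bounded solution on $[0,\infty)$, estimate \eqref{step1} holds with the term $d_\la:=\la\|\tP_\la v(0)\|_2+\la\|\tP_\la z_+\|_2$ added on the right. The constants depend only on $\gamma$ and $M$.
\end{lemma}

\begin{proof}
By duality, it suffices to bound $\langle v(t),Q^\pm y\rangle$ for $\|y\|_2\leq1$. Let $T=\la^{1/8}$. For the outgoing part, \eqref{eqv} and \eqref{eqZ} give
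\begin{align*}
\langle v(t),\varphi(0)\rangle&=\int_0^T\langle iF(t+s),\varphi(s)\rangle\,ds-\langle D(t+T),\varphi(T)\rangle\\
&\quad+\int_T^\infty\langle iS(t+s),\varphi(s)\rangle\,ds+\langle e^{-itH}z_+,\varphi(0)\rangle .
\end{align*}
By \eqref{io2}, $\|\varphi(s)\|_3\lesssim(\la^{1/2}|s|)^{-1/3}$. Using also \eqref{io3}, we find
\begin{gather*}
\int_0^T\|\varphi\|_3\,ds+\sup_{s\geq T}\|\varphi(s)\|_3\lesssim\la^{-1/12},\\
\int_0^\infty\|\varphi\|_\infty\,ds\lesssim\la^{-1/2},\qquad\int_T^\infty\|\varphi\|_\infty\,ds\lesssim\la^{-1-1/32}.
\end{gather*}
H\"older's inequality now bounds the first three terms. If $R\geq1$, the region $|x|\leq c_0R$ contributes $O(\la^{-M}\N_\la(0))$ by \eqref{io1}.

The incoming part is treated in the same way, backward in time. For a solution on $[0,\infty)$ we stop at $s=-t$. This produces the term $\langle v(0),\varphi(-t)\rangle$ and, if $t>T$, one more term containing $D$.
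\end{proof}

To estimate the sources, let $\la\geq64$ and put
$$u_\lo=P_{\leq\la/64}u,\qquad u_\hi=u-u_\lo,\qquad b=|u|+|u_\lo|.$$
Then $\tP_\la$ annihilates every polynomial of degree at most six in $u_\lo$, its conjugate, and their derivatives. We may write
$$
N(u)-N(u_\lo)=N'+N'',\qquad|N'|\lesssim b|u_\hi|,\qquad|N''|\lesssim b^4|u_\hi| .
$$
Let $F'$ and $F''$ be the parts of $\tP_\la F$ arising from $N'+\Phi(u_\lo)$ and from $N''$. Define
$$
\tilde\eps_\la:=\min\Bigl\{1,\ \la^{-1}+\sum_{\nu\geq1}\min(1,\tfrac\nu\la)\,\eps_\nu\Bigr\},
$$
so that $\|\nabla u_\hi\|_2+\la^{-1}\|\nabla^2u_\lo\|_2\lesssim\tilde\eps_\la$.

\begin{lemma}\label{L:src}
With this decomposition, $\N_\la(0)\lesssim\tilde\eps_\la$ and
$$\|F''\|_1\lesssim\|b^4u_\hi\|_1\lesssim\la^{-1/2}.$$
\end{lemma}

\begin{proof}
The bound on $F''$ follows from $\|b\|_6\lesssim1$ and $\|u_\hi\|_3\lesssim\la^{-1/2}$. Next, we have $\|N'\|_{3/2}\lesssim\|u_\hi\|_2\lesssim\la^{-1}\tilde\eps_\la$ and
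$$
\|\nabla^2\Phi(u_\lo)\|_{3/2}\lesssim\|u_\lo\|_6\|\nabla^2u_\lo\|_2+\|\nabla u_\lo\|_3^2\lesssim\|\nabla^2u_\lo\|_2\lesssim\la\tilde\eps_\la .
$$
Together these give $\la\|F'\|_{3/2}\lesssim\tilde\eps_\la$.

In $D$, and in the polynomial part of $\Sigma$, we subtract the same expression formed with $u_\lo$. We have
$$\|\bar u\nabla u-\bar u_\lo\nabla u_\lo\|_{3/2}+\|q(u)-q(u_\lo)\|_{L^2\cap L^3}\lesssim\|\nabla u_\hi\|_2,$$
so these terms contribute $O(\tilde\eps_\la)$ by H\"older's inequality. Finally, $|\nabla\Pi_g|\lesssim|q||\nabla u|$ is integrable, so $\|\tP_\la\Pi_g\|_1\lesssim\la^{-1}$.
\end{proof}

The term $F''$ is energy-critical. To absorb it we must rule out concentration.

\begin{lemma}\label{L:conc}
For every $\eta>0$ there is $r_0>0$ such that $|u(t,x)|\leq\eta|x|^{-1/2}$ for $|x|\leq r_0$. This holds for all $t$, uniformly over non-radiating solutions of size at most $K$. It also holds for $t\geq1$ for any one bounded solution on $[0,\infty)$.
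\end{lemma}

\begin{proof}
By Lemma~\ref{L:src} and \eqref{disp}, $\|P_\la e^{-isH}F\|_\infty\lesssim s^{-1/2}+\la^{-1/2}s^{-3/2}$. We apply Duhamel's formula for \eqref{eqv} on $[t-1,t]$, and bound the contribution of $v(t-1)$ by \eqref{nr} or \eqref{Cauchy}. For $0<T\leq1$ this gives
\begin{equation}\label{nowaste}
\|P_\la e^{-iTH}v(t)\|_\infty\lesssim1+\la^{-1/2}T^{-1/2}+\la^{1/2}\|\nabla P_\la v(0)\|_2 ,
\end{equation}
where the last term is absent in the non-radiating case.

Suppose that $|u_n(t_n,x_n)|>\eta|x_n|^{-1/2}$ with $x_n\to0$. Choose dyadic $\la_n\sim|x_n|^{-1}$ and set
$$y_n(t,x)=\la_n^{-1/2}u_n(t_n+\la_n^{-2}t,\la_n^{-1}x).$$
As in Lemma~\ref{L:weak}, a subsequence converges to a solution $y\in L^\infty_t\dot H^1_x\cap L^{10}_{t,x}(\R\times\R^3)$ of $(i\partial_t+\Delta)y=\kappa|y|^4y$. By radial symmetry, $y_n(0)\to y(0)$ locally uniformly away from the origin, so $y\neq0$. We have $\la_n^{-2}H(\la_n\xi)\to|\xi|^2$ and $U(\la_n\xi)\to1$ smoothly for $\xi\ne0$. Hence \eqref{nowaste} passes to the limit:
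\begin{equation}\label{nowaste2}
\|P_\mu e^{i\tau\Delta}y(t)\|_\infty\lesssim\mu^{-1/2}\tau^{-1/2}\quad\text{for all }\mu,\tau>0\text{ and }t\in\R .
\end{equation}

Fix $a\in\R^3$ and let $z=y(\cdot,\cdot+a)-y\in L^\infty_t(L^2\cap L^6)$. Then $|(i\partial_t+\Delta)z|\leq\mathcal V|z|$ with $\mathcal V\in L^{5/2}_{t,x}$. Divide $\R$ into finitely many intervals on which $\mathcal V$ is small. The Strichartz inequality shows that $z\in L^{10/3}_{t,x}$ and that $e^{-it\Delta}z(t)$ converges in $L^2$ as $t\to-\infty$. The limit is zero by \eqref{nowaste2}, and a second application of the Strichartz inequality gives $z=0$. Thus $y$ is constant in $x$, and so $y=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{P:smooth}
{\rm(i)} For a bounded solution on $[0,\infty)$,
$$\sum_{\la\geq1}\sup_{t\geq1}\|\nabla P_\la u(t)\|_2^2<\infty.$$
{\rm(ii)} For non-radiating solutions of size at most $K$ and every $k$,
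$$\|\nabla u\|_{L^\infty_tH^k_x}+\|\psi\|_{C^k(\R\times\R^3)}\lesssim_k1 .$$
\end{proposition}

\begin{proof}
In case (i), we first translate time by one unit. By Lemma~\ref{L:conc} and \eqref{Strauss}, $|u|$ is bounded both by $C|x|^{-1/2}$ and by $\eta|x|^{-1/2}+C_\eta$. Convolution with the kernel of $P_{\leq\la/64}$ preserves such bounds up to a constant. Therefore $b^4\lesssim\eta|x|^{-2}+C_\eta(1+|x|)^{-2}$. Splitting the integral at $|x|=\nu^{-1}$, we have $\int|x|^{-2}|P_\nu u|\,dx\lesssim\nu^{1/2}\|P_\nu u\|_2$. Lemmas~\ref{L:step} and \ref{L:src} now give
\begin{equation}\label{rec}
\eps_\la\leq Cd_\la+C\eta\sum_{\nu\geq\max(1,\la/64)}(\la/\nu)^{1/2}\eps_\nu+C_\eta\la^{-1/32}\tilde\eps_\la ,
\end{equation}
with $d_\la=0$ in case (ii). For $\la<64$ this is trivial.

The sum in \eqref{rec} defines a positive operator. It is bounded on $\ell^2$, and on $\ell^\infty$ with weight $\la^s$ uniformly for $0\leq s\leq1$. As $\eps\in\ell^\infty$, we may fix $\eta$ small and remove the sum by a Neumann series. Since $d_\la\in\ell^2$ and $\tilde\eps_\la\leq1$, this proves (i).

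In case (ii), the same argument shows that $\eps_\la\lesssim\la^{-s}$ implies $\eps_\la\lesssim\la^{-s-1/32}$ for $0\leq s\leq\frac34$. Hence $\eps_\la\lesssim\la^{-3/4}$, and $u$ is bounded in $L^\infty_{t,x}$.

We continue by induction, now taking $F''=0$. Suppose $\eps_\la\lesssim\la^{-s}$ for some $s>0$. For smooth $G$ and an integer $k>s+1$, Moser's inequality gives
$$
\|P_{>\la}G(u)\|_2\lesssim\|G(u)-G(P_{\leq\la}u)\|_2+\la^{-k}\|\nabla^kP_{\leq\la}u\|_2\lesssim\la^{-1-s}.
$$
Write $N=u_1G_1(u)+u_2G_2(u)$ with $G_j(0)=0$, and $\Pi=q\cdot(\Pi/q)$ with both factors in $L^2$. Then $N$, $D$, and $\Sigma$ are built from products of two factors, of which at least one must have frequency $\gtrsim\la$. Placing the other in $L^6$ or $L^2$, we obtain $\N_\la(0)\lesssim\la^{-s}$. By \eqref{step1}, $\eps_\la\lesssim\la^{-s-1/32}$. This bounds all spatial derivatives, and the equation then bounds the time derivatives.
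\end{proof}

In particular, the convergence in Lemma~\ref{L:limnr}(b) holds in $C^\infty_{\rm loc}$. The last two lemmas of this section concern nonlinearities that are polynomial, or nearly so, on the range of $\rho$. Their constants may depend on the polynomial. Set
$$
\T_\la(R):=\sup_t\bigl\{\la\|P_{>\la}u\|_{L^2(|x|>R)}+\|\nabla P_{>\la}u\|_{L^2(|x|>R)}\bigr\}.
$$

\begin{lemma}\label{L:tail}
Let $u$ be non-radiating. Suppose that $f=f_0+g_1$ on an interval containing the range of $\rho$, where $f_0$ is a polynomial, $g_1$ vanishes for $|\rho-1|\leq c_1$, and $\|g_1\|_{C^1}\leq1$. For every $k$ there is $R_k$ such that for $\la\geq1$,
$$
\T_\la(0)\lesssim_k\la^{-k}+\|g_1\|_{C^1},\qquad\T_\la(R_k)\lesssim_k\la^{-k}.
$$
The constants and $R_k$ depend only on $k$, $K$, $f_0$, $c_1$, and $\|u\|_{L^\infty_{t,x}}$.
\end{lemma}

\begin{proof}
By \eqref{Strauss}, the contributions of $g_1$ to $N$ and $\Pi$ are supported in a fixed ball $|x|\leq R_0$. They add $O(\|g_1\|_{C^1})$ to $\N_\la(0)$ and, by pseudolocality, $O(\la^{-M})$ to $\N_\la(R)$ for $R\geq2R_0$.

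The remaining terms are polynomials. We subtract their values at $u_\lo=P_{\leq\la/C}u$, which $\tP_\la$ annihilates when $C$ is large. Since $u$ is bounded, the differences in $N$ and $|u|^2$, in $\bar u\nabla u$, and in $\Sigma$ are bounded pointwise by multiples of
\begin{gather*}
b|u_\hi|,\qquad|u||\nabla u_\hi|+|\nabla u_\lo||u_\hi|,\\
(|\nabla u|+|\nabla u_\lo|)|\nabla u_\hi|+(|q(u)|+|q(u_\lo)|)|u_\hi|,
\end{gather*}
respectively. Using $\|\nabla u_\lo\|_6\lesssim\la$, we obtain, for $\la\geq C$ and $R\geq2R_0$,
$$
\N_\la(0)\lesssim\T_{\la/C}(0)+\|g_1\|_{C^1},\qquad\N_\la(R)\lesssim\T_{\la/C}(R/2)+\la^{-M}.
$$
Insert these bounds into \eqref{step1} and \eqref{step2}, and sum over frequencies, using pseudolocality to pass from $v$ to $u$ and $\nabla u$. If $\T_\la(0)\lesssim\la^{-s}+\|g_1\|_{C^1}$ for all $\la$, the same then holds with $s+\frac1{32}$. Likewise, if $\T_\la(R)\lesssim\la^{-s}$ for all $\la$ with $R\geq R_0$, then $\T_\la(CR)\lesssim\la^{-s-1/32}$. We start from $s=0$ and iterate.
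\end{proof}

The next argument is in the spirit of the regularity theory of Hale and Raugel \cite{HR} for attractors.

\begin{lemma}\label{L:an}
If $u$ is non-radiating and $f$ agrees with a polynomial on the range of $\rho$, then $\psi$ is real-analytic.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:smooth} and the equation, $x_n:=\|\partial_t^nu\|_{L^\infty_tH^2_x}/n!$ is finite for $n\geq1$. Put $x_0=1$. Let $d\geq2$ bound the degrees of $N$ and $\Sigma$ as polynomials in $u$, $\bar u$, and their gradients. Let $p_n$ be the coefficient of $s^n$ in $(\sum x_js^j)^d$. We have $u\in L^6\cap L^\infty$, $\nabla u\in H^1$, and $q\in H^2$. The Leibniz rule therefore gives, uniformly in $n\geq0$,
\begin{multline*}
\|\partial_t^n(f\psi)\|_2+\|\nabla^2\partial_t^nN\|_{3/2}+\|\nabla^2\partial_t^n|u|^2\|_{3/2}\\
+\|\nabla\partial_t^n(\bar u\nabla u)\|_{3/2}+\|\nabla\partial_t^n\Sigma\|_1\lesssim n!\,p_n .
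\end{multline*}

The proof of Lemma~\ref{L:step} is linear, so it applies to $\partial_t^nv$. This function has no radiation term, because at each frequency it is a uniform limit of difference quotients of $v$. We use \eqref{step1} above a frequency $\Lambda$, and the equation below it, to get
$$
x_n\leq C\Lambda^{-1/32}p_n+C_\Lambda p_{n-1},\qquad n\geq1.
$$
Now $p_n-dx_n$ involves only $x_1,\dots,x_{n-1}$. Fixing $\Lambda$ large, we find $x_n\leq C(p_n-dx_n)+Cp_{n-1}$. Thus $\sum_{n\geq1}x_ns^n$ is majorized by the solution $Y(s)$ of
$$
Y=C\bigl[(1+Y)^d-1-dY\bigr]+Cs(1+Y)^d,\qquad Y(0)=0,
$$
which is analytic near $0$ by the implicit function theorem.

Hence $\psi$ and $\bar\psi$ extend holomorphically in time, to functions $\psi$ and $\psi^*$ of $(t+i\sigma,x)$. As these are harmonic in $(t,\sigma)$, they solve the elliptic system
$$
(\partial_t^2+\partial_\sigma^2+\Delta)(\psi,\psi^*)=(-i\psi_t,\,i\psi^*_t)+f(\psi\psi^*)(\psi,\psi^*),
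$$
where $f$ denotes the polynomial. Continuous solutions are smooth by elliptic regularity, and smooth solutions of analytic elliptic systems are analytic \cite{Morrey}.
\end{proof}

\section{Proof of Theorem~\ref{T:attr}}\label{S:attr}

In view of Propositions~\ref{P:wp} and \ref{P:smooth} and Lemmas~\ref{L:weak} and \ref{L:limnr}, the theorem follows from case (a) of the next result.

\begin{proposition}\label{P:strong}
Let $u_n\rightharpoonup u^\infty$ be as in Lemma~\ref{L:limnr}. Put $\ell_n=\ulin(t_n)$ in case {\rm(a)} and $\ell_n=0$ in case {\rm(b)}. Then
$$
\|u_n(0)-\ell_n-u^\infty(0)\|_{\dot H^1}+\|q(u_n(0))-2\Re\ell_n-q(u^\infty(0))\|_2\to0 .
$$
\end{proposition}

\begin{proof}
Both differences tend weakly to zero. Their parts at frequencies above $\Lambda$ are small for large $\Lambda$, uniformly in $n$. For the first, this is Proposition~\ref{P:smooth}. For the second, it follows from $\nabla q\in L^2+L^{3/2}$. It thus suffices to prove that, for fixed $\Lambda$, their parts below frequency $\Lambda$ are precompact.

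Consider case (a), and let $Y(t)=Z(t)-e^{-itH}z_+$. For any $\la$ and $R$, \eqref{eqZ} gives
\begin{align*}
\langle Y(t),Q^+y\rangle&=\int_0^\infty\langle iS(t+s),e^{-isH}Q^+y\rangle\,ds,\\
\langle Y(t),Q^-y\rangle&=\langle Y(0),e^{itH}Q^-y\rangle-\int_{-t}^0\langle iS(t+s),e^{-isH}Q^-y\rangle\,ds .
\end{align*}
The term containing $Y(0)$ is $O(\|\tP_\la Y(0)\|_2)$. By \eqref{io1}, it tends to zero as $t\to\infty$, uniformly for $\|y\|_2\leq1$. Using \eqref{io3} and \eqref{SD}, we obtain
\begin{equation}\label{tight}
\begin{gathered}
\sup_t\|P_\la Y(t)\|_2\lesssim\la+\|\tP_\la Y(0)\|_2,\\
\limsup_{t\to\infty}\|P_\la Y(t)\|_{L^2(|x|>R)}\lesssim(1+\la R)^{-1/4}.
\end{gathered}
\end{equation}
The first bound is square-summable over $\la\leq1$, and the second makes each $P_\la Y(t_n)$ precompact. Hence $P_{\leq\Lambda}Y(t_n)$ is precompact in $L^2$. In case (b), the same bounds hold for $Y=Z_n$ uniformly in $t$ and $n$, without the term $Y(0)$, and we reach the same conclusion.

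Since $2\Re Y=q-2\Re\ulin$, this settles the second difference. For the first, \eqref{D} gives
\begin{equation}\label{grad}
\nabla(u-\ulin)=\nabla V^{-1}Y-\Re(\bar u\nabla u)-i\nabla\Delta^{-1}\dv\Im(\bar u\nabla u).
\end{equation}
The operator $\nabla V^{-1}P_{\leq\Lambda}$ is bounded on $L^2$. By \eqref{Strauss}, $\|\bar u\nabla u\|_{L^2(|x|>R)}\lesssim R^{-1/2}$, while $P_{\leq\Lambda}1_{|x|\leq R}$ is compact from $L^{3/2}$ to $L^2$. So $P_{\leq\Lambda}(\bar u_n\nabla u_n)$ is precompact in $L^2$ as well.
\end{proof}

\section{Radiation from level sets of the density}\label{S:gen}

\begin{proposition}\label{P:gen}
There is a dense $G_\delta$ set $\G\subset\Sw$ such that for $g\in\G$, every non-radiating solution has the following properties for all $t$.
\begin{itemize}
\item[(i)] For each $c\neq1$, every zero of $\rho(t,\cdot)-c$ has finite order.
\item[(ii)] Let $c\neq1$ be a positive rational. If $\rho(t,\cdot)-c$ has a zero of even order, then it has a zero at which $\rho_r=\rho_t=0$.
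\end{itemize}
\end{proposition}

We cover the exceptional nonlinearities by countably many closed sets. For an integer $K\geq1$, let $A_K$ be the set of $g$ admitting a non-radiating solution of size at most $K$ and a point $r\in[0,K]$ with
$$|\rho(0,r)-1|\geq K^{-1}\quad\text{and}\quad\partial_r^j\rho(0,r)=0\text{ for all }j\geq1.$$
For $c$ as in (ii), let $B_{c,K}$ be the set of $g$ admitting a non-radiating solution of size at most $K$ with the following structure. There are at most $K$ points $r_j\in[-K,K]$, separated by at least $K^{-1}$, and integers $1\leq n_j\leq K$, at least one of them even, such that
\begin{equation}\label{struct}
\begin{gathered}
K^{-1}\leq\frac{|\rho(0,r)-c|}{\prod_j\min(1,|r-r_j|)^{n_j}}\leq K\quad\text{for all }r\in\R\setminus\{r_j\},\\
|\rho_t(0,r_j)|\geq K^{-1}\quad\text{whenever }n_j\geq2 .
\end{gathered}
\end{equation}
These sets are closed, by Lemma~\ref{L:limnr} and Proposition~\ref{P:smooth}. Let $\G$ be the complement of their union. By translation in time, (i) and (ii) hold for $g\in\G$. It remains to show that each set has empty interior.

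Every $g\in\Sw$ has a neighborhood on which non-radiating solutions of size at most $K$ satisfy a uniform bound $\rho\leq\rho_{\max}$. Functions that are polynomial on $[0,\rho_{\max}]$ are dense in this neighborhood. By Lemma~\ref{L:an}, none of them lies in $A_K$, because $\rho(0,\cdot)$ would then be a constant other than $1$. Thus Proposition~\ref{P:gen} follows from Baire's theorem and the next lemma.

\begin{lemma}
The set $B_{c,K}$ has empty interior.
\end{lemma}

\begin{proof}
Suppose not. As just explained, there is then an interior point $g_0$ whose nonlinearity agrees on $[0,\rho_{\max}]$ with a polynomial $f_0$. Fix $\chi\in C^\infty_c(-1,1)$ with $\int\chi=1$. For large dyadic $\Lambda$, put
$$
g_1(\rho)=\delta\,\chi\Bigl(\frac{\rho-c}\ell\Bigr),\qquad\ell=\Lambda^{-5},\qquad\delta=\ell^m .
$$
Then $g_1\to0$ in $C^{m-1}$ as $\Lambda\to\infty$. We fix $m\geq4$ so large that two conditions hold for all large $\Lambda$. First, $g_0+g_1\in B_{c,K}$; let $\psi$ be a corresponding solution. Second, $\psi$ is bounded in $C^{k_0}(\R\times\R^3)$ uniformly in $\Lambda$, where $k_0=K+100$. This is possible by Proposition~\ref{P:smooth}. All constants below are independent of $\Lambda$.

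By \eqref{struct} and the implicit function theorem, there is $\tau_0>0$ such that in the strip $|t|\leq\tau_0$ the level set $\{\rho=c\}$ consists of one regular arc near each $r_j$. If $n_j=1$, the arc is a graph over $t$. If $n_j\geq2$, it is a graph
\begin{equation}\label{Tj}
t=T_j(x)=\kappa_jx^{n_j}+O(|x|^{n_j+1}),\qquad x=r-r_j,\qquad|\kappa_j|\sim1,
\end{equation}
on which $|T_j'|\sim|x|^{n_j-1}$ and $|T_j^{(l)}|\lesssim|x|^{\max(n_j-l,0)}$. Fix a real $\eta\in C^\infty_c(-\tau_0,\tau_0)$ with $\eta(0)=1$.

\smallskip
\noindent\textbf{Step 1: Test functions.}
Choose a dyadic $\mu\sim\Lambda^{1/2}$ and write $\psi=\psi^\flat+w$ with $w=P_{>\mu}u$. The derivatives of $\psi^\flat$ up to order $k_0$ are bounded, and each further derivative in $r$ costs a factor $\mu$. Let $\rho^\flat=|\psi^\flat|^2$. The linearized operator on the line is
$$
\mathcal Lz=iz_t+z_{rr}-\alpha z-\beta\bar z,\qquad\alpha=f_0(\rho^\flat)+\rho^\flat f_0'(\rho^\flat),\quad\beta=f_0'(\rho^\flat)(\psi^\flat)^2 .
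$$
It is symmetric for the real inner product on $\R\times\R$. For $\xi\in[\Lambda,2\Lambda]$ and $\zeta\in\{1,i\}$, set
$$
z=\zeta e^{i(\xi r-\xi^2t)}A+\bar\zeta e^{-i(\xi r-\xi^2t)}\bar B,\qquad A=\sum_{j=0}^{14}\xi^{-j}A_j,\quad B=\sum_{j=0}^{14}\xi^{-j}B_j .
$$
Here $A_0=\eta(t)$, $B_0=B_1=0$, and, with $\mathcal P=i\partial_t+\partial_r^2-\alpha$,
\begin{gather*}
2i\partial_rA_{j+1}=-\mathcal PA_j+\beta B_j,\qquad A_{j+1}(t,0)=0,\\
2\bar B_{j+2}=\mathcal P\bar B_j-2i\partial_r\bar B_{j+1}-\beta\bar A_j .
\end{gather*}
The amplitudes are supported in $|t|<\tau_0$. On bounded sets of $r$ they have $k_0-40$ bounded derivatives, and further derivatives in $r$ cost $\mu$ each. Direct substitution gives $\mathcal Lz=O(\Lambda^{-13})$ on such sets.

\smallskip
\noindent\textbf{Step 2: The source does not radiate.}
Multiplying the equation by $r$ and expanding $f_0(\rho)\psi$ about $\psi^\flat$, we obtain
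$$
rg_1(\rho)\psi=\mathcal Lw^\sharp+\bigl[(i\partial_t+\partial_r^2)(r\psi^\flat)-rf_0(\rho^\flat)\psi^\flat\bigr]+O(|r||w|^2).
$$
Apply Lemma~\ref{L:tail} with $k=10m+20$. Let $\chi_1\in C^\infty_c(\R)$ equal $1$ on $|r|\leq R_k+1$ and on the support of $g_1(\rho)$. We pair the identity above with $\chi_1z$.

The bracket contributes $O(\Lambda^{-M})$, by repeated integration by parts in $r$. By Hardy's inequality, the last term contributes $O(\T_\mu(0)^2)$. Finally,
$$
\langle\mathcal Lw^\sharp,\chi_1z\rangle=\langle w^\sharp,\chi_1\mathcal Lz\rangle+\langle w^\sharp,[\partial_r^2,\chi_1]z\rangle=O\bigl(\Lambda^{-13}\T_\mu(0)+\Lambda\T_\mu(R_k)\bigr).
$$
Lemma~\ref{L:tail} gives $\T_\mu(0)\lesssim\delta/\ell$ and $\T_\mu(R_k)\lesssim\Lambda^{-5m-10}$. All these terms are therefore $O(\delta\ell\Lambda^{-3})$. Combining the two choices of $\zeta$, we conclude that
$$
\iint g_1(\rho)\,a\,e^{i(\xi^2t-\xi r)}\,dt\,dr=O(\delta\ell\Lambda^{-3}),
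$$
where
$$a:=r(\psi\bar A+\bar\psi\bar B)=r\bigl(\eta\psi+O(\xi^{-1})\bigr).$$

Let $I(c',\xi)$ be the integral of $ae^{i(\xi^2t-\xi r)}/|\nabla_{t,r}\rho|$ over the curve $\{\rho=c'\}$, with respect to arc length. For $c'$ near $c$ we have $|\partial_{c'}I|\lesssim\Lambda^2$. Since $\ell\Lambda^2=\Lambda^{-3}$, the coarea formula gives
\begin{equation}\label{small}
I(c,\xi)=O(\Lambda^{-3})\quad\text{for all }\xi\in[\Lambda,2\Lambda].
\end{equation}

\smallskip
\noindent\textbf{Step 3: Different arcs do not cancel.}
The arcs with $n_j=1$ contribute $O(\Lambda^{-3})$ to $I(c,\xi)$, by integration by parts in $t$. An arc with $n=n_j\geq2$ contributes $e^{-i\xi r_j}I_j(\xi)$, where
$$
I_j(\xi)=\int e^{i(\xi^2T_j(x)-\xi x)}\,a_j(x,\xi)\,dx,\qquad a_j=\frac a{|\rho_t|}(T_j(x),r_j+x).
$$
Let $\theta=\frac2{2n-1}$. For $|x|\gtrsim\Lambda^{-\theta}$, the derivative of the phase has size $\Lambda^2|x|^{n-1}\gg\Lambda$. Each integration by parts there gains $\Lambda^{-2}|x|^{-n}\lesssim\Lambda^{-2/3}$. Thus $I_j=J_j+O(\Lambda^{-3})$, where $J_j$ is the same integral with a smooth cutoff to $|x|\leq\Lambda^{-\theta}$. On the support of that cutoff, $|\xi T_j|+|x|\lesssim\Lambda^{-1/(2n-1)}$. Hence
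$$
|\partial_\xi^lJ_j|\lesssim_l\Lambda^{-l/(2K)}\quad\text{for all }l\geq0 .
$$

Fix $j$ with $n_j$ even. Choose a Schwartz function $\Gamma$, with uniformly bounded seminorms, such that $\int\Gamma(\xi')e^{i\xi'r}\,d\xi'$ equals $1$ near $r_j$ and $0$ near each of the other points $r_l$. Let $\xi=\frac32\Lambda$. Taylor expansion of $J_l$ about $\xi$ gives
$$
\int_{|\xi'|\leq\Lambda/2}\Gamma(\xi')e^{-i(\xi-\xi')r_l}J_l(\xi-\xi')\,d\xi'=\delta_{jl}\,e^{-i\xi r_j}J_j(\xi)+O(\Lambda^{-3}).
$$
Summing over $l$ and using \eqref{small}, we obtain
\begin{equation}\label{small2}
I_j(\xi)=O(\Lambda^{-3}).
\end{equation}

\smallskip
\noindent\textbf{Step 4: One arc radiates.}
Write $n=n_j$, $h=\xi^{-1/(n-1)}$, and $\omega=\xi h$. Substituting $x=hy$, we have
$$
I_j(\xi)=h\int e^{i\omega(h^{-n}T_j(hy)-y)}\,(r_j+hy)\,\tilde a(hy,\xi)\,dy .
$$
Here $\tilde a$ has bounded derivatives, and $|\tilde a(0,\xi)|\sim1$ because $c>0$. By \eqref{Tj}, the function $h^{-n}T_j(hy)-y$ differs from $\kappa_jy^n-y$ by $O(h)$ on compact sets, together with its first ten derivatives. For large $|y|$, its derivative has size $|y|^{n-1}$, which controls the tails by integration by parts. Since $\rho$ is even, either $r_j=0$ or $|r_j|\geq\frac1{2K}$.

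If $n=2$, then $\omega=1$. We divide the integral by $r_j\tilde a(0,\xi)$ when $r_j\neq0$, and by $h\tilde a(0,\xi)$ when $r_j=0$. Up to $o(1)$, the result is, respectively,
$$
\int e^{i(\kappa_jy^2-y)}\,dy\quad\text{or}\quad\int y\,e^{i(\kappa_jy^2-y)}\,dy=\frac1{2\kappa_j}\int e^{i(\kappa_jy^2-y)}\,dy .
$$
These Fresnel integrals have size comparable to $1$. Thus $|I_j|\gtrsim h^2\sim\Lambda^{-2}$.

If $n\geq4$, then $\omega\to\infty$. As $n$ is even, the phase has exactly one critical point $y_*$. It is non-degenerate and satisfies $|y_*|\sim1$. Stationary phase gives
$$|I_j|\sim h\,\omega^{-1/2}|r_j+hy_*|\gtrsim h^2\omega^{-1/2}\gtrsim\Lambda^{-7/6}.$$
In both cases we contradict \eqref{small2} for large $\Lambda$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

\begin{proposition}\label{P:rigid}
If $g\in\G$ and $W\geq0$, then the only non-radiating solution is $u\equiv0$.
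\end{proposition}

\begin{proof}
Let $u$ be non-radiating. By \eqref{Strauss}, there is $R$ such that $|u|\leq\frac12$ for $r\geq R$.

\smallskip
\noindent\textbf{Step 1: Extrema of the density.}
We claim that $\rho(t,0)$ is a constant $\rho_0$. Otherwise, its range over some compact time interval $I$ contains a compact interval $C\subset(0,\infty)\setminus\{1\}$ of positive length. The set $\{(t,r)\in I\times\R:\rho\in C\}$ is compact. By Sard's theorem, the critical values of $\rho$ on this set form a closed null set, so some rational $c\in C$ is not among them. At a time when $\rho(t,0)=c$, the even function $\rho(t,\cdot)-c$ has a zero of even order at the origin. This contradicts Proposition~\ref{P:gen}.

Next we claim that zeros \emph{persist}: if $\psi(t_0,r_0)=0$ and $J$ is a small compact interval centered at $r_0$, then $\psi(t,\cdot)$ vanishes somewhere in $J$ for all $t$ near $t_0$. Indeed, the zero is isolated in $r$ by Proposition~\ref{P:gen}(i). For $t$ near $t_0$, the continuous function $\min_J\rho(t,\cdot)$ is therefore attained in the interior of $J$, at a zero of even order of $\rho(t,\cdot)-\min_J\rho(t,\cdot)$. The preceding argument shows that this function is constant.

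\smallskip
\noindent\textbf{Step 2: The phase does not wind.}
Suppose $\rho_0>0$, and define
$$
\Theta(t):=\int_0^R\Im\frac{\psi_r}\psi\,dr-\operatorname{Arg}\psi(t,R).
$$
Since zeros have finite order, the integrand is bounded for each $t$, and the phase jumps by a multiple of $\pi$ across each zero. Thus $\psi(t,0)=\pm\sqrt{\rho_0}\,e^{-i\Theta(t)}$.

We show that $\Theta$ is continuous. We use the local model familiar from the study of zeros of parabolic equations \cite{Ang}. Let $r_0$ be a zero of $\psi(t_0,\cdot)$ of order $n$. Put $\tau=t-t_0$ and $x=r-r_0$, and assign them weights $2$ and $1$. The part of lowest weight in the Taylor series of $\psi$ solves the free one-dimensional equation, so it is determined by its value at $\tau=0$. It is therefore a Hermite polynomial,
$$
P(\tau,x)=a\,e^{i\tau\partial_x^2}x^n=a\,x^e\prod_k(x^2+ia_k\tau),\qquad a\neq0,\quad a_k>0,
$$
where $e\in\{0,1\}$ is the parity of $n$.

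Let $s=|\tau|^{1/2}$, and take $\sigma$ small and $L$ large. For $Ls\leq|x|\leq\sigma$ we have $\psi=ax^n(1+O(\sigma+L^{-2}))$. So $\psi$ has no zeros there, and this region contributes $O(\sigma+L^{-2})$ to $\Theta$.

On $|y|\leq L$, the functions $s^{-n}\psi(t,r_0+sy)$ converge in $C^2$ to $P(\pm1,y)$ as $\pm\tau\downarrow0$. If $n$ were even, $\psi(t,\cdot)$ would have no zeros near $r_0$, contrary to Step~1. So $n$ is odd, and by Step~1 the rescaled function has a zero $y_\tau$, which tends to $0$. After division by the real factor $y-y_\tau$, the rescaled function converges in $C^1$ to $P(\pm1,y)/y$. This limit is even and does not vanish. The contribution of $|y|\leq L$ to $\Theta$ therefore tends to zero. Away from the zeros the integrand is continuous, so $\Theta$ is continuous at $t_0$.

We next show that $\Theta$ is bounded. Given any times $t_k$, pass to a subsequence along which $\psi(t_k,\cdot)$ converges in $C^\infty_{\rm loc}$ to a time slice of a non-radiating solution. The limit has finitely many zeros, all of finite order. Near a zero where it behaves like $ax^n$, Rolle's theorem shows that $\Re(\bar a\psi(t_k,\cdot))$ has at most $n$ zeros for large $k$. Between these zeros, $\psi$ stays in a half-plane. So this neighborhood contributes at most $(n+1)\pi$ to $|\Theta(t_k)|$. Away from the zeros of the limit, the integrand is uniformly bounded. This proves the claim.

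It follows that $\Theta$ is smooth and bounded, with $\Im(\bar\psi\psi_t)(t,0)=-\rho_0\Theta'(t)$. If $\rho_0=0$, the same identity holds with $\Theta:=0$.

\smallskip
\noindent\textbf{Step 3: The Morawetz identity.}
Multiplying \eqref{nls} by $2\bar\psi_r$ and taking real parts gives
$$
\partial_t\Im(\bar\psi\psi_r)+\partial_r\bigl[|\psi_r|^2-\Im(\bar\psi\psi_t)-2W(\rho)\bigr]+\tfrac4r|\psi_r|^2=0 .
$$
By Proposition~\ref{P:smooth}, the bracket vanishes at infinity and $\int_0^\infty|\psi_r|\,dr\lesssim1$. Integrating in $r$, we obtain \eqref{Mor}. Hence the bounded function
$$
\mathcal M(t):=\int_0^\infty\Im(\bar\psi\psi_r)\,dr-\rho_0\Theta(t)
$$
satisfies
$$
\mathcal M'(t)=-2W(\rho_0)-4\int_0^\infty\frac{|\psi_r|^2}r\,dr\leq0 .
$$
In particular, $\iint r^{-1}|\psi_r|^2\,dr\,dt<\infty$. Every limit of time translates of $\psi$, as the times tend to $\pm\infty$, is therefore constant in $r$, and so equals $1$.

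Thus $\psi(t)\to1$ in $C^1_{\rm loc}$ as $t\to\pm\infty$. Since $\int_{R'}^\infty|\psi_r|\,dr\lesssim(R')^{-1/2}$ for every $R'$, it follows that $\mathcal M(t)\to0$ at both ends. As $\mathcal M$ is monotone, it vanishes identically. Hence $\psi_r\equiv0$ and $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $g\in\G$, and assume (i). By Proposition~\ref{P:wp}, every radial solution is global and bounded. By Proposition~\ref{P:rigid}, every limit $u^\infty$ in Theorem~\ref{T:attr} vanishes. This is \eqref{scat}. Negative times follow from the symmetry $\psi(t)\mapsto\bar\psi(-t)$.

Conversely, suppose $W(\rho_1)<0$. Consider radial data with $\psi=\sqrt{\rho_1}$ on a large ball, and $\psi=1$ outside a layer of unit width around that ball. Such data have negative energy. On the other hand, \eqref{disp} and density show that $\ulin(t)\to0$ in $L^6$, so the same is true of any solution that scatters. Since $W\gtrsim-|u|^6$, such a solution has $E(u)\geq0$. Thus (ii) fails.
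\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:open}]
Let $C_K$ be the set of $g$ admitting a non-zero non-radiating solution of size at most $K$. We claim that $C_K$ is closed.

For such a solution, put $A=\sup_t\|u(t)\|_\E>0$. As $u$ is bounded, we have $\|\Sigma\|_1\lesssim A^2$, and $\N_\la(0)\lesssim A^2$ with $F''=0$. The proof of \eqref{tight} gives $\|P_{\leq1}Z\|_2\lesssim A^2$, and \eqref{step1} gives $\|\nabla P_{>1}u\|_2\lesssim A^2$. Using \eqref{grad} and $\|P_{>1}q\|_2\lesssim\|\nabla u\|_2$, we obtain $A\lesssim A^2$. Hence $A\gtrsim1$.

Now let $g_n\in C_K$ converge to $g$. After translating in time, the corresponding solutions satisfy $\|u_n(0)\|_\E\gtrsim1$. By Proposition~\ref{P:strong}, their limit is non-zero. So $g\in C_K$, which proves the claim.

Each point of $\mathcal U$ has an open neighborhood $\mathcal O\subset\mathcal U$ on which all solutions with $E(u)\leq E_0$ have size at most some $K$. The set $\mathcal O\setminus C_K$ is open. It contains $\mathcal O\cap\G$ by Proposition~\ref{P:rigid}, so it is dense in $\mathcal O$. By Theorem~\ref{T:attr}, for $g\in\mathcal O\setminus C_K$ all these solutions scatter. We take the union of the sets $\mathcal O\setminus C_K$.
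\end{proof}

\end{document}
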